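# Deterministic Approximate Counting at the Uniqueness Threshold of Spin Systems

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic quasi-polynomial-time approximation scheme for the partition function of every fixed antiferromagnetic two-state spin system that satisfies the uniqueness condition, *equality included*. The system may have an external field, and the graph may be irregular and of unbounded degree. Previous deterministic polynomial-time schemes need a gap from the threshold. At the threshold, the best deterministic bound was $\exp(O(n^c))$ for a constant $c<1$, for the hardcore and Ising models of bounded degree.

At the threshold, correlations no longer decay exponentially. We split the vertices into polylogarithmically many *isolated sets*, each of which is weakly dependent once the later sets are fixed. The spins of one set are then fixed gradually by Gaussian external fields, and we prove that Gaussians of bounded independence suffice.

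Without an external field, we also give an FPRAS at the threshold on arbitrary graphs. This settles the boundary case of the randomized classification.

## 1 Introduction

Let $G=(V,E)$ be a simple graph on $n\ge2$ vertices. A configuration $\sigma$ colors each vertex blue ($+1$) or green ($-1$). An edge has weight $\beta$ if both ends are blue, $\gamma$ if both are green, and $1$ otherwise. Each blue vertex has weight $\lambda$. The partition function is
$$
Z(G)=\sum_\sigma \lambda^{\#\text{blue vertices}}\,\beta^{\#\text{blue edges}}\,\gamma^{\#\text{green edges}}.
$$
The system is *antiferromagnetic* if $\beta\gamma<1$. The hardcore model is the case $\beta=0$, $\gamma=1$, and the Ising model is the case $\beta=\gamma$.

The approximability of an antiferromagnetic system is governed by uniqueness of the Gibbs measure on regular trees. For $\lambda=1$ and $0\le\beta<1$, Li, Lu and Yin [LLY12] gave an FPTAS on arbitrary graphs when $\Gamma(\beta)<\gamma<1/\beta$. Their threshold $\Gamma(\beta)$ is defined with real degrees. In [LLY13] they reached the threshold $\Gamma^*(\beta)\le\Gamma(\beta)$ defined with integer degrees, and allowed external fields and degree bounds. Beyond the threshold there is no FPRAS unless $\mathrm{NP}=\mathrm{RP}$ [SS14, GŠV16].

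These results all exclude the threshold itself. There the error of a truncated tree recursion decreases only polynomially in its depth, so truncation does not give an efficient algorithm.

### 1.1 Main results

We show that the non-strict uniqueness condition suffices to approximate $Z(G)$ deterministically, within relative error $\varepsilon$, in time
$$
\exp\big(\log^{O(1)}(n/\varepsilon)\big).
$$
The following cases are covered.

- The systems of [LLY12] at $\gamma=\Gamma^*(\beta)$, on arbitrary graphs. Here we also give an FPRAS.
- The systems of [LLY13], with non-strict inequalities in the uniqueness condition. One example is the hardcore model at $\lambda_c(\Delta)=(\Delta-1)^{\Delta-1}/(\Delta-2)^\Delta$, for fixed maximum degree $\Delta$.
- The ferromagnetic Ising model at $\beta=\Delta/(\Delta-2)$, for fixed maximum degree $\Delta$.

For the critical hardcore and Ising models, this lowers the deterministic running time of Chen, Chen, Yin and Zhang [CCYZ25, Theorem 1.5] from $\exp(O(n^c))$ to quasi-polynomial. We do not obtain an FPTAS at the threshold. Strictly inside the uniqueness region, the known FPTAS remains faster than our algorithm.

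### 1.2 Technical contributions

1. **A substitute for the gap.** At the threshold, the tree recursion still does not expand mean-square errors along a non-backtracking random walk. Suppose that a walk from any vertex of a set $W$ is unlikely to reach another vertex of $W$ before it meets a fixed vertex. Then the spins in $W$ are weakly dependent under *all* external fields on $W$. Polylogarithmically many such sets cover the graph.

2. **The recursion as a proof of pseudorandomness.** Our algorithm never evaluates the self-avoiding walk tree. It averages a Langevin chain on the fields of $W$ over a small sample space. Under Gaussian noise, every message in the tree is close to a polynomial of low degree. These polynomials nearly satisfy the recursion, and this depends only on low moments of the noise. Stability of the recursion then forces them to be close to the messages under bounded independence as well.

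### 1.3 Related works

The self-avoiding walk recursion is due to Weitz [Wei06]. It was applied to general antiferromagnetic systems in [LLY12, SST14, LLY13]. Yin and Zhang [YZ26] recently made the running-time exponent independent of the degree for the hardcore and Ising models, assuming a fixed gap.

At the threshold, the known efficient algorithms are randomized. Polynomial mixing for the hardcore and Ising models was proved in [CCYZ25], and [JLY26] determines the polynomial mixing window of the hardcore model. General antiferromagnetic systems are treated in [CJMYZ26], where the graph must be regular if $\gamma\ge1$. This leaves out the arbitrary graphs of [LLY12]. Miao [Mia26] asks for an FPTAS for the critical ferromagnetic Ising model. Theorem 8 gives the quasi-polynomial version.

We borrow the following tools.

- The potential function and Lemma 12 are from [LLY13]. Measuring errors in a power mean over walks appears in [SSŠY17] and [YZ26].
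- The construction of isolated sets is modeled on the diagonally dominant subsets in the Laplacian solver of [KLPSS16].
- The random fields are those of stochastic localization [Eld13, CE22]. Derandomizing by small steps that polarize the variables is an idea of [CHHL19].
- Bounding Appell polynomials by an iterated Poincaré inequality is a known device; see [LL22], and [BK26] for recent work on these polynomials.
- Sums of Gaussian vectors of bounded independence were used as a generator by Kane [Kan11].
- Section 6 follows the localization argument of [CCYZ25].

## 2 Definitions and Statements of Results

Except in Theorem 8, we assume $0\le\beta\le\gamma$, $\gamma>0$, $\beta\gamma<1$ and $\lambda>0$. The condition $\beta\le\gamma$ can be arranged by exchanging the colors. The parameters are fixed reals whose digits are computable in polynomial time, such as algebraic numbers. Constants may depend on them unless called absolute. Logarithms are natural.

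For an integer $d\ge1$, let $\hat x_d$ be the positive fixed point of $f_d(x)=\lambda\big(\frac{\beta x+1}{x+\gamma}\big)^d$, and put
$$
\alpha_d=|f_d'(\hat x_d)|=\frac{d(1-\beta\gamma)\hat x_d}{(\beta\hat x_d+1)(\hat x_d+\gamma)}.
$$
The uniqueness condition on the $(d+1)$-regular tree is $\alpha_d\le1$.

**Definition 1.** A graph is *admissible* if $\alpha_{\deg(v)-1}\le1$ for every vertex $v$ of degree at least $2$.

For $\lambda=1$ and $0\le\beta<1$, let
$$
\Gamma^*(\beta)=\inf\{\gamma\in[1,1/\beta):\alpha_d\le1\text{ for all integers }d\ge1\}.
$$

Fix an admissible graph $G$ and an integer $2\le D\le n$.

**Definition 2.** An *instance* $(U,b)$ consists of a set $U$ of vertices of degree at most $D$, and a color $b_e$ for the outer end of each edge $e$ leaving $U$. Its partition function $Z_{U,b}$ sums over colorings of $U$. It includes the weights of the vertices in $U$ and of all edges meeting $U$. A vertex of $U$ is *blocked* if $\beta=0$ and it has a boundary edge whose outer end is blue.

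The all-green coloring shows that $Z_{U,b}>0$. Fixing a vertex to a feasible color produces a smaller instance and an explicit positive factor.

The *non-backtracking walk* along $(v_0,v_1)$ chooses $v_{i+1}$ uniformly among the neighbors of $v_i$ other than $v_{i-1}$. It stops if there is none. For $S\subseteq V$ and $w,u\notin S$, let
$$
q_S(w,u)=\sum_{x\sim w}\Pr\big[\text{in the walk along }(w,x),\text{ the first of }v_1,\dots,v_n\text{ outside }S\text{ is }u\big].
$$

We use two small positive rational constants. The absolute constant $\tau\le1/24$ is fixed in Lemma 16. The constant $\eta\le\tau$ is fixed after Lemma 13.

**Definition 3.** A set $W\subseteq U$ is *isolated in $U$* if
$$
\sum_{u\in W\setminus\{w\}}q_{U\setminus W}(w,u)\le(\eta/D)^2\qquad\text{for all }w\in W.
$$

An isolated set is an independent set. If $W$ is isolated in $U$ and $U'\subseteq U$, then $W\cap U'$ is isolated in $U'$.

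For $h\in\mathbb R^W$, multiply the weight of $\sigma$ by $\exp(\sum_{w\in W}h_w\sigma_w)$, and call the resulting partition function $Z_{U,b}(h)$. The vector of mean spins on $W$ is $m(h)=\nabla\log Z_{U,b}(h)$. For an unblocked $w\in W$, define $\theta_w$ by
$$
m_w(h)=\tanh\big(h_w+\theta_w(h)\big).
$$

**Theorem 4 (Weak Dependence on Isolated Sets).** *Let $(U,b)$ be an instance and let $W$ be isolated in $U$. For all $h,h'\in\mathbb R^W$:*

1. $\|m(h)-m(h')\|_\infty\le2\|h-h'\|_\infty$ *and* $0\preceq\nabla^2\log Z_{U,b}(h)\preceq2I$;
2. $|\theta_w(h)-\theta_w(h')|\le\tau/2$ *for every unblocked $w\in W$.*

Suppose that no vertex of $W$ is blocked, and that we are given rationals $\bar\theta_w$ with
$$
|\theta_w(h)-\bar\theta_w|\le\tau\qquad\text{for all }h\text{ and }w. \tag{1}
$$
Define
$$
\Phi(h)=\sum_{w\in W}\operatorname{sech}(h_w+\bar\theta_w).
$$
This measures how many spins of $W$ the field leaves undecided. Our main technical theorem computes $m$ from its values at fields with smaller $\Phi$.

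**Theorem 5 (Deterministic Localization).** *There is an absolute constant $C_0\ge1$ with the following property in the setting above. Let $0<\delta\le\delta'\le\tau/32$, $L=\log(n/\delta)$ and $\bar\Phi\ge C_0L$. Suppose that an oracle always returns a vector in $[-1,1]^W$, and that on a query $x$ with $\Phi(x)\le(1-\tau/16)\bar\Phi$ this vector is within $\delta'$ of $m(x)$ in each coordinate.*

*Then a deterministic algorithm, given $h$, returns a vector in $[-1,1]^W$ using $\exp(O(D^2L^{11}))$ time and queries. If $\Phi(h)\le\bar\Phi$, this vector is within $12\delta'$ of $m(h)$ in each coordinate. Every query is $h$ plus a vector of $O(L)$-bit binary numbers.*

These two theorems yield the main result.

**Theorem 6.** *There is a deterministic algorithm that, given an admissible graph $G$ and $\varepsilon\in(0,1)$, approximates $Z(G)$ within a factor $1\pm\varepsilon$ in time $\exp(O(\log^C(n/\varepsilon)))$. The constant $C$ is absolute.*

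**Theorem 7.** *Let $\lambda=1$ and $0\le\beta<1<\gamma<1/\beta$. If $\gamma\ge\Gamma^*(\beta)$, then Theorem 6 applies to all graphs, and there is also an FPRAS for all graphs. If $\gamma<\Gamma^*(\beta)$, there is no FPRAS unless $\mathrm{NP}=\mathrm{RP}$.*

The hardness statement is due to [SS14]. What is new in Theorem 7 is the case of equality.

**Theorem 8.** *Fix $\Delta\ge3$ and $\beta,\gamma,\lambda>0$ with $1<\sqrt{\beta\gamma}\le\Delta/(\Delta-2)$. Then the conclusion of Theorem 6 holds for graphs of maximum degree at most $\Delta$.*

Section 3 derives Theorem 6 from Theorems 4 and 5. Section 4 collects the consequences of the uniqueness condition. Section 5 proves Theorems 4, 5 and 8, and Section 6 proves Theorem 7.

## 3 An Approximation Scheme for the Partition Function

In this section we assume Theorems 4 and 5. We first partition the vertices.

**Lemma 9.** *Let $V'$ be the set of vertices of degree at most $D$. In polynomial time one can find sets $\emptyset=U_0\subset U_1\subset\dots\subset U_M=V'$, with $M=O(D^3\log n)$, such that $U_j\setminus U_{j-1}$ is isolated in $U_j$ for every $j$.*

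**Proof.** Given $U_{j-1}$, let $R=V'\setminus U_{j-1}$. Compute $q=q_{U_{j-1}}$ on $R\times R$ by dynamic programming over directed edges. Its row sums are at most $D$.

Distribute $R$ into $K=\lceil2D^3/\eta^2\rceil$ classes, one vertex at a time. Put $w$ in a class that minimizes the sum of $q(w,u)+q(u,w)$ over its present members $u$. At the end, the sum of $q(w,u)$ over ordered pairs of distinct vertices in a common class is at most $D|R|/K$.

By Markov's inequality, at least half of the vertices $w$ have total weight at most $2D/K\le(\eta/D)^2$ to the rest of their class. Some class contains at least $|R|/(2K)$ such vertices. Add them to $U_{j-1}$ to form $U_j$. Each round shrinks $R$ by a factor $1-1/(2K)$ or better. ∎

The next lemma removes one set of the partition.

**Lemma 10.** *There is an absolute constant $C_1$ with the following property. Let $W$ be isolated in $U$, let $\varepsilon\in(0,1)$, and put $\delta=\varepsilon n^{-C_1}$ and $L=\log(n/\delta)$. Then $\log Z_{U,b}$ can be computed within $\varepsilon$ using $\exp(O(D^2L^{11}\log n))$ time and queries. Each query asks for some $\log Z_{U\setminus W,b'}$ within $\delta/10$.*

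**Proof.** Fix the blocked vertices of $W$ to green and remove them from $U$ and $W$. Since $W$ is independent, every coloring of $W$ now has positive total weight. Under any field $h$, this weight is an explicit factor times some $Z_{U\setminus W,b'}$. So one query gives its logarithm within $\delta/8$.

*The offsets.* With $h=0$, take half the log-odds of $w$ given that the rest of $W$ is green. This is a limit of values of $\theta_w$, as the other fields tend to $-\infty$. We compute it within $\tau/2$ and call the result $\bar\theta_w$. Theorem 4 gives (1).

*Fields with $\Phi(h)\le C_0L$.* Put $z=h+\bar\theta$, and let $\sigma^*_w$ be the sign of $z_w$, chosen arbitrarily if $z_w=0$. Given any colors of the other vertices of $W$, (1) bounds the probability of $\sigma_w\ne\sigma^*_w$ by
$$
e^{-2|z_w|+2\tau}\le2\operatorname{sech}z_w.
$$
Let $J=\lceil11C_0L\rceil$. By a union bound over sets of $J$ vertices, the probability of at least $J$ disagreements is at most
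$$
(2C_0L)^J/J!\le2^{-J}\le\delta/128.
$$
We enumerate the $n^{O(L)}$ colorings of $W$ with fewer disagreements and take their weighted mean. This gives $m(h)$ within $\delta$. Call this procedure $\mathrm{Mean}_0$.

*General fields.* For $i\ge1$, let $\mathrm{Mean}_i$ be the algorithm of Theorem 5 with oracle $\mathrm{Mean}_{i-1}$ and
$$
\bar\Phi=\Phi_i:=C_0L(1-\tau/16)^{-i},\qquad\delta'=12^{i-1}\delta.
$$
Let $i_*=\lceil(16/\tau)\log n\rceil$, and choose $C_1$ so that $12^{i_*}\delta\le\tau\varepsilon/(100n)$. By induction on $i\le i_*$, the procedure $\mathrm{Mean}_i(h)$ has error at most $12^i\delta$ whenever $\Phi(h)\le\Phi_i$. Since $\Phi(0)\le n\le\Phi_{i_*}$, this applies to $\mathrm{Mean}_{i_*}(0)$. All fields that occur have $O(L)$ bits per coordinate, and weights are stored by their logarithms.

*The partition function.* We finish by self-reduction.

> **Algorithm 1: Estimate $\log Z_{U,b}$.**
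>
> 1. While $W\ne\emptyset$:
>    - compute $\bar\theta$ and $\hat m=\mathrm{Mean}_{i_*}(0)$ for the current instance;
>    - choose $w\in W$, fix it to the sign of $\hat m_w$, and remove it from $U$ and $W$;
>    - record $-\log\frac{1+|\hat m_w|}{2}$.
> 2. Query the logarithm of the remaining partition function.
> 3. Return the sum of this answer, the recorded numbers, and the logarithms of the explicit factors from all fixed vertices.

Each estimated probability is at least $1/2$, so each recorded number has error at most $2\cdot12^{i_*}\delta$. The total error is below $\varepsilon$. The running time follows from Theorem 5 and $i_*=O(\log n)$. ∎

**Proof of Theorem 6.** If $\gamma\le1$, admissible graphs have bounded degree by Lemma 11 below. We then take $D=O(1)$ so that $V'=V$.

If $\gamma>1$, a vertex of degree $d$ is blue with probability at most $\lambda\gamma^{-d}$, because $\beta<1/\gamma$. Take $D=O(\log(n/\varepsilon))$ such that either $n\lambda\gamma^{-D}\le\varepsilon/4$ or $D=n$. Fixing all vertices outside $V'$ to green loses at most an $\varepsilon/4$ fraction of $Z(G)$.

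It remains to compute $\log Z_{V',b}$ within $\varepsilon/4$, where $b$ is all green. Apply Lemma 10 recursively along the sets of Lemma 9, ending with $Z_\emptyset=1$. Each round divides the required error by $n^{O(1)}$. Hence $L=O(D^3\log^2(n/\varepsilon))$ in all $M$ rounds, and the logarithm of the running time is
$$
O(MD^2L^{11}\log n)=O\big(D^{38}\log^{24}(n/\varepsilon)\big).
$$
Thus $C=62$ suffices. We have not optimized this exponent. ∎

## 4 The uniqueness threshold

**Lemma 11.** *If $\gamma\le1$, then $\alpha_d>1$ for all sufficiently large $d$.*

**Proof.** Here $\beta<1$, and
$$
\alpha_d=\frac{d(1-\beta\gamma)}{\beta\hat x_d+1+\beta\gamma+\gamma/\hat x_d}.
$$
If $\alpha_d\le1$ infinitely often, then along a subsequence either $\hat x_d=O(1/d)$ or $\hat x_d\to\infty$. In the first case, $\hat x_d\ge\lambda(1+\hat x_d)^{-d}=\Omega(1)$. In the second case, $\hat x_d=\lambda(\beta+o(1))^d\to0$. Both are contradictions. ∎

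We write the recursion in logarithmic coordinates:
$$
\varphi(\ell)=\log\frac{\beta e^\ell+1}{e^\ell+\gamma},\qquad
H(\ell)=-\varphi'(\ell)=\frac{(1-\beta\gamma)e^\ell}{(\beta e^\ell+1)(e^\ell+\gamma)}.
$$
We set $\varphi(+\infty)=\log\beta$ and $\varphi(-\infty)=-\log\gamma$. Note that $0<H(\ell)<\min\{1,e^\ell/\gamma\}$.

The next inequality is from [LLY13]. We include a proof that covers the case $\alpha_d=1$.

**Lemma 12.** *Suppose $\alpha_d\le1$. For real $\ell_1,\dots,\ell_d$ and $\ell_0=\log\lambda+\sum_{i=1}^d\varphi(\ell_i)$,*
$$
H(\ell_0)\sum_{i=1}^dH(\ell_i)\le\frac{\alpha_d}{d}.
$$

**Proof.** As a function of $z=\varphi(\ell)$,
$$
H=\frac{1+\beta\gamma-\gamma e^z-\beta e^{-z}}{1-\beta\gamma}
$$
is concave. By Jensen's inequality it suffices to prove $d^2H(\ell)H(F(\ell))\le\alpha_d$, where $F(\ell)=\log\lambda+d\varphi(\ell)$.

Let $s=(\log H)'$. Both
$$
s(\ell)=1-\frac{\beta e^\ell}{\beta e^\ell+1}-\frac{e^\ell}{e^\ell+\gamma}
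\qquad\text{and}\qquad
\frac{s(\ell)}{H(\ell)}=\frac{\gamma e^{-\ell}-\beta e^\ell}{1-\beta\gamma}
$$
are strictly decreasing. The product $H\cdot(H\circ F)$ tends to zero at $\pm\infty$. Its logarithmic derivative is $H\chi$, where $\chi=s/H-d\,(s\circ F)$ is strictly decreasing. So the maximum is attained at the unique zero $x$ of $\chi$. With $y=F(x)$, we have $s(x)=dH(x)s(y)$.

At $\hat\ell=\log\hat x_d$ we have $dH(\hat\ell)=\alpha_d$ and $\chi(\hat\ell)=(1-\alpha_d)s(\hat\ell)/H(\hat\ell)$. There are three cases.

- If $s(\hat\ell)=0$, then $x=y=\hat\ell$, and the maximum is $\alpha_d^2\le\alpha_d$.
- If $s(\hat\ell)>0$, then $y\le\hat\ell\le x$, and $s$ is positive on $[y,\hat\ell]$.
- If $s(\hat\ell)<0$, then $x\le\hat\ell\le y$, and $s$ is negative on $[\hat\ell,y]$.

In each of the last two cases, $dH(x)=s(x)/s(y)\le1$ and $dH(y)\le dH(\hat\ell)=\alpha_d$. ∎

Section 5 uses the uniqueness condition only through the following lemma.

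**Lemma 13.** *There are a function $\Psi:\mathbb R\to\mathbb R$ and a constant $B\ge1$ with the following properties. In (b) and (c), $d\ge1$ satisfies $\alpha_d\le1$, and $\ell_0=\log\lambda+\sum_{i=1}^d\varphi(\ell_i)$. Some of the arguments $\ell_i$ may be held fixed at $\pm\infty$, provided $\ell_0$ is finite. The others are real variables.*

- **(a)** $|\varphi(x)-\varphi(y)|\le|\Psi(x)-\Psi(y)|\le|x-y|$.
- **(b)** $|\Psi(\ell_0)-\Psi(\ell_0')|^2\le\frac1d\sum_i|\Psi(\ell_i)-\Psi(\ell_i')|^2$, *where the sum is over the real arguments.*
- **(c)** $|\Psi(\ell_0)-\Psi(\ell_0')|\le B$.
- **(d)** *Each $\psi\in\{\varphi,\tanh,\operatorname{sech}\}$ is $1$-Lipschitz and satisfies $|\psi^{(j)}|\le2^jj!$ on $\mathbb R$ for all $j\ge1$.*

**Proof.** Let $\Psi(\ell)=\int_{-\infty}^\ell\sqrt H$. Part (a) follows from $H\le\sqrt H\le1$.

The derivative of $\Psi(\ell_0)$ with respect to $\Psi(\ell_i)$ is $-\sqrt{H(\ell_0)H(\ell_i)}$. By Lemma 12, taking limits for the infinite arguments, the gradient has squared norm at most $1/d$. The mean value theorem gives (b).

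For (c), note that $\ell_0\le\log\lambda-d\log\gamma$. This is bounded above by a constant, using Lemma 11 if $\gamma<1$. So $0\le\Psi(\ell_0)\le B$ for a constant $B$.

On the strip $|\operatorname{Im}z|\le\pi/4$ we have $|\tanh z|\le1$ and $|\operatorname{sech}z|\le\sqrt2$. Also
$$
\varphi'(\ell)=\tfrac12\tanh\tfrac{\ell+\log\beta}{2}-\tfrac12\tanh\tfrac{\ell-\log\gamma}{2},
$$
where the first term is $-\frac12$ if $\beta=0$. Cauchy's estimates give the derivative bounds in (d), and the Lipschitz bounds are immediate. ∎

We now fix a positive rational $\eta\le\tau/B$.

## 5 Deterministic Localization

Fix an instance $(U,b)$ and a set $W$ isolated in $U$. Set $h_u=0$ for $u\notin W$. For a random variable, $\|\cdot\|_p$ denotes the $L^p$ norm.

### 5.1 Stability of the recursion

A *node* is a tuple $a=(U',b',u,e)$. Here $(U',b')$ is an instance with $u\in U'\subseteq U$, and $e$ is either a boundary edge at $u$ or absent. We say that $a$ is *at* $u$, and call it a *root* if $e$ is absent. Let $\ell_a(h)$ be the log-odds that $u$ is blue in this instance, with field $h$ and with $e$ deleted.

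If $u$ is blocked by an edge other than $e$, then $\ell_a\equiv-\infty$. Otherwise $\ell_a$ is real, and we call $a$ *live*.

We recall Weitz's recursion in this notation. Let $e_1,\dots,e_p$ be the edges from $u$ to its neighbors $u_1,\dots,u_p$ in $U'$. On $U'\setminus\{u\}$ these become boundary edges. Let $F_+(h)$ and $F_-(h)$ be the log-partition functions of $U'\setminus\{u\}$ when their outer ends are all blue and all green, respectively. For a live node,
$$
\ell_a(h)=\text{constant}+2h_u+F_+(h)-F_-(h). \tag{2}
$$

Change these outer ends from green to blue one at a time. The $i$th change adds $\varphi(\ell_{a_i})$ to the log-partition function. Here $a_i=(U'\setminus\{u\},b_i,u_i,e_i)$, and $b_i$ colors $e_1,\dots,e_{i-1}$ blue and $e_i,\dots,e_p$ green.

Thus $\ell_a$ equals $\log\lambda+2h_u$ plus one value of $\varphi$ for each edge at $u$ other than $e$. Boundary edges contribute $\varphi(\pm\infty)$. Call the live $a_i$ the *children* of $a$. Collecting the constant terms gives
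$$
\ell_a(h)=c_a+2h_u+\sum_{a'\text{ child of }a}\varphi(\ell_{a'}(h)). \tag{3}
$$
From now on all nodes are live.

For a non-root node $a$ at $u$, set $p_a=1$ if $u\in W$. Otherwise set
$$
p_a=\frac1{\deg(u)-1}\sum_{a'\text{ child of }a}p_{a'},
$$
with $p_a=0$ if there are no children.

Let $a$ be a node at $w\in W$. The sum of $p_{a'}$ over its children is the total non-backtracking probability of a family of self-avoiding paths from $w$, through $U\setminus W$, to $W\setminus\{w\}$. By isolation it is at most $(\eta/D)^2$. Cauchy–Schwarz gives
$$
\sum_{a'\text{ child of }a}\sqrt{p_{a'}}\le\eta/\sqrt D. \tag{4}
$$

The following lemma says that an approximate solution of (3) is close to the exact one. The loss is polynomial in $n$, although there are exponentially many nodes.

**Lemma 14.** *Let $h,\tilde h\in\mathbb R^W$ and $(\tilde\ell_a)$ be square-integrable random variables on one probability space. Suppose that $\|h_w-\tilde h_w\|_2\le\omega$ for all $w$, and that every node $a$, at a vertex $u$, satisfies*
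$$
\Big\|\tilde\ell_a-c_a-2\tilde h_u-\sum_{a'\text{ child of }a}\varphi(\tilde\ell_{a'})\Big\|_2\le\zeta.
$$
*Then every node $a$ at a vertex $w\in W$ satisfies*
$$
\big\|(\ell_a(h)-2h_w)-(\tilde\ell_a-2\tilde h_w)\big\|_2\le4\eta\omega+2Dn\zeta. \tag{5}
$$
*Moreover, for every node $a$ at any vertex $u$, the function $\ell_a(h)-2h_u$ is $4D$-Lipschitz in the maximum norm.*

**Proof.** Let $\mathcal E$ be the maximum of $\|\ell_a(h)-\tilde\ell_a\|_2$ over nodes at vertices of $W$. Put $y_a=\|\Psi(\ell_a(h))-\Psi(\tilde\ell_a)\|_2$. We claim that every non-root node $a=(U',b',u,e)$ satisfies
$$
y_a\le\mathcal E\sqrt{p_a}+|U'|\zeta. \tag{6}
$$
If $u\in W$, or if $a$ has no children, this follows from Lemma 13(a). Otherwise parts (a) and (b) give
$$
y_a\le\zeta+\Big(\frac1{\deg(u)-1}\sum_{a'}y_{a'}^2\Big)^{1/2}.
$$
Induction on $|U'|$ and Minkowski's inequality prove (6).

For a node at $w\in W$, the left side of (5) is at most $\zeta+\sum_{a'}y_{a'}$. By (4) and (6), this is at most $\eta\mathcal E+Dn\zeta$. Hence $\mathcal E\le2\omega+\eta\mathcal E+Dn\zeta$. So $\mathcal E\le4\omega+2Dn\zeta$, and (5) follows.

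For the last assertion, take deterministic $h,\tilde h$, with $\tilde\ell_a=\ell_a(\tilde h)$ and $\zeta=0$. Then (6) gives $y_{a'}\le4\omega$ for each of the at most $D$ children in (3). ∎

**Proof of Theorem 4.** The root of $(U,b)$ at an unblocked $w$ has log-odds $2h_w+2\theta_w(h)$. By (5) with $\zeta=0$, the function $\theta_w$ is $2\eta$-Lipschitz in the maximum norm. A blocked vertex has constant mean. So $m$ is $2$-Lipschitz in the maximum norm. Its Jacobian is a covariance matrix with absolute row sums at most $2$, which proves part 1.

For part 2, consider a non-root node $a$ at a vertex outside $W$. We claim that
$$
|\Psi(\ell_a(h))-\Psi(\ell_a(h'))|\le B\sqrt{Dp_a}.
$$
If $a$ has a child at a vertex of $W$, then $p_a\ge1/D$ and Lemma 13(c) applies. Otherwise the claim follows by induction from Lemma 13(b).

The children of the root at $w$ are outside $W$. So (3), (4) and Lemma 13(a) give $2|\theta_w(h)-\theta_w(h')|\le B\eta\le\tau$. ∎

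### 5.2 A random step that decreases $\Phi$

From now on we work in the setting of Theorem 5, with $\Phi(h)\le\bar\Phi$. Put $z=h+\bar\theta$. Let $\nu$ be the distribution on $\mathbb R^W$ with density proportional to
$$
Z_{U,b}(x)\exp\big(-|x-h|^2/(2\tau)\big).
$$
Completing the square shows that $\nu$ is the law of $h+\tau\sigma_W+\sqrt\tau\,g$. Here $\sigma$ has the Gibbs distribution with field $h$, and $g$ is an independent standard Gaussian. Given that this vector equals $x$, the configuration $\sigma$ has the Gibbs distribution with field $x$. Therefore
$$
m(h)=\mathbb E_{x\sim\nu}\,m(x). \tag{7}
$$
The same identity holds with any positive variance in place of $\tau$.

We approximate $\nu$ by a Langevin chain with step size $\kappa\le1/2$. Its input is $g=(g_0,\dots,g_T)\in(\mathbb R^W)^{T+1}$. Define
$$
Y_0=\sqrt\tau\,g_0,\qquad Y_{t+1}=(1-\kappa)Y_t+\sqrt{\tau(2\kappa-\kappa^2)}\,g_{t+1},
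$$
and, with $\pi_{t,s}=\kappa(1-\kappa)^{t-1-s}$,
$$
X_t=h+Y_t+\tau\Big((1-\kappa)^t\tanh z+\sum_{s<t}\pi_{t,s}\,m(X_s)\Big). \tag{8}
$$
The expression in parentheses is a convex combination of vectors in $[-1,1]^W$. In this subsection $g$ is a standard Gaussian, so each $Y_t$ has law $N(0,\tau I)$.

**Lemma 15.** *For suitable $\kappa=\Theta(\delta^2/n)$ and $T=\lceil\kappa^{-1}\log(1/\kappa)\rceil$, we have $\|\mathbb E\,m(X_T)-m(h)\|_\infty\le\delta$.*

**Proof.** We use the standard synchronous coupling, as in [Dal17]. The diffusion
$$
dX^*=(h-X^*+\tau m(X^*))\,ds+\sqrt{2\tau}\,d\mathbf B_s
$$
has stationary law $\nu$. Start it from $\nu$, and define $s_0$ by $e^{-s_0}=1-\kappa$. Variation of constants gives
$$
\begin{aligned}
X^*((t+1)s_0)={}&(1-\kappa)X^*(ts_0)+\kappa h+\tau\int_0^{s_0}e^{s-s_0}m(X^*(ts_0+s))\,ds\\
&+\sqrt{\tau(2\kappa-\kappa^2)}\,g_{t+1},
\end{aligned}
$$
with independent standard Gaussians $g_{t+1}$. Use these in (8). Then $X_t$ obeys the same recurrence with the integral replaced by $\kappa m(X_t)$.

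The $L^2$ norm of $|X^*(s)-h|$ is $O(\sqrt n)$. So $X^*$ moves by $O(\sqrt{n\kappa})$ in $L^2$ during one step. By Theorem 4, $m$ is $2$-Lipschitz in the Euclidean norm. The $L^2$ distance $d_t$ between $X_t$ and $X^*(ts_0)$ therefore satisfies
$$
d_0=O(\sqrt n),\qquad d_{t+1}\le(1-\kappa+2\tau\kappa)d_t+O(\kappa\sqrt{n\kappa}).
$$
Hence $d_T=O(\sqrt{n\kappa})$, and (7) completes the proof. ∎

**Lemma 16.** *If the absolute constant $\tau$ is small enough, then for every $t$ and every integer $1\le r\le\tau\bar\Phi/32$,*
$$
\mathbb E\,\Phi(X_t)^r\le\big((1-3\tau/16)\bar\Phi\big)^r.
$$

**Proof.** By (1) and (8),
$$
|m_w(X_s)-\tanh z_w|\le\min\{2,|Y_{s,w}|+2\tau\}.
$$
Define
$$
u_w=Y_{t,w}+\tau\tanh z_w,\qquad
\xi_w=\tau\sum_{s<t}\pi_{t,s}\min\{2,|Y_{s,w}|+2\tau\}.
$$
Then $|X_{t,w}-h_w-u_w|\le\xi_w\le2\tau$ and $\|\xi_w\|_2=O(\tau^{3/2})$. Since $\log\operatorname{sech}$ is $1$-Lipschitz,
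$$
\operatorname{sech}(X_{t,w}+\bar\theta_w)\le V_w:=e^{\xi_w}\operatorname{sech}(z_w+u_w).
$$
The variables $V_w$ are independent and lie in $[0,2]$.

Uniformly in $z$, Taylor's theorem gives
$$
\frac{\operatorname{sech}(z+u)}{\operatorname{sech}z}=1-u\tanh z+\big(\tanh^2z-\tfrac12\big)u^2+O(|u|^3e^{|u|}).
$$
We have $\mathbb Eu_w=\tau\tanh z_w$ and $\mathbb Eu_w^2=\tau+O(\tau^2)$. By Cauchy–Schwarz, the factor $e^{\xi_w}$ changes the expected ratio by $O(\tau^{3/2})$. Thus
$$
\mathbb EV_w\le\big(1-\tau/2+O(\tau^{3/2})\big)\operatorname{sech}z_w.
$$
The implied constant is absolute. Fix $\tau$ so that the factor is at most $1-\tau/4$.

Let $S=\sum_wV_w$. For $c\ge0$ and $j\ge1$, independence gives
$$
\mathbb E(S+c)^j\le(\mathbb ES+c)\,\mathbb E(S+c+2)^{j-1}.
$$
So $\mathbb ES^r\le(\mathbb ES+2r)^r$. Finally, $\mathbb ES+2r\le(1-\tau/4+\tau/16)\bar\Phi$. ∎

### 5.3 Dimension-free derivative bounds

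For a smooth map $F$ between Euclidean spaces, let $\|\nabla^jF\|$ be the supremum of the Frobenius norm of the tensor $\nabla^j\langle v,F\rangle(x)$, over points $x$ and unit vectors $v$. Put
$$
[F](s)=\sum_{j\ge1}\frac{\|\nabla^jF\|}{j!}\,s^j.
$$
This quantity is subadditive in $F$, and
$$
[F\circ X](s)\le[F]\big([X](s)\big). \tag{9}
$$
To see (9), apply Faà di Bruno's formula to $\nabla^j\langle v,F\circ X\rangle$. Consider a partition of the $j$ indices into blocks of sizes $j_1,\dots,j_p$. Up to a permutation of indices, its term is the image of $\nabla^p\langle v,F\rangle$ under the tensor product of the linear maps $y\mapsto\nabla^{j_i}\langle y,X\rangle$. Its norm is therefore at most $\|\nabla^pF\|\prod_i\|\nabla^{j_i}X\|$. Summing over partitions gives (9).

**Lemma 17.** *Let $F$ be smooth with $0\preceq\nabla^2F\preceq2I$. Let $\nu_y$ have density proportional to $\exp(F(x)-2|x-y|^2)$. If $f$ is $K$-Lipschitz in the Euclidean norm, then the function $\bar f(y)=\mathbb E_{\nu_y}f$ satisfies $\|\nabla^j\bar f\|\le K3^jj!$ for all $j\ge1$.*

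**Proof.** The negative log-density of $\nu_y$ has Hessian at least $2I$. By the Brascamp–Lieb inequality [BL76],
$$
\operatorname{Var}_{\nu_y}(v)\le\tfrac12\,\mathbb E_{\nu_y}|\nabla v|^2.
$$
For a symmetric tensor $S$ of order $j$, define the Appell polynomial
$$
A_S(x)=\Big\langle S,\ \nabla_t^j\,\frac{e^{\langle t,x\rangle}}{\mathbb E_{x'\sim\nu_y}e^{\langle t,x'\rangle}}\Big|_{t=0}\Big\rangle.
$$
For $j\ge1$ it has mean zero, and $\partial_iA_S=jA_{S(i,\cdot)}$. Applying the variance inequality $j$ times gives $\|A_S\|_2\le2^{-j/2}j!\,|S|_F$.

Replacing $y$ by $y+t/4$ tilts $\nu_y$ by $e^{\langle t,x\rangle}$. Hence
$$
\langle S,\nabla^j\bar f(y)\rangle=4^j\operatorname{Cov}_{\nu_y}(f,A_S).
$$
Since $\operatorname{Var}(f)\le K^2$ and $4/\sqrt2<3$, Cauchy–Schwarz proves the lemma. ∎

**Lemma 18.** *Regard $X_t$ as a function of $g$. Let $u$ be any of $X_{t,w}+\bar\theta_w$, $\ell_a(X_t)$ and $\ell_a(X_t)/2$. Let $\psi\in\{\varphi,\tanh,\operatorname{sech}\}$. Then both $f=u$ and $f=\psi(u)$ satisfy*
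$$
\|\nabla^jf\|\le(100D)^jj!\qquad\text{for all }j\ge1. \tag{10}
$$

**Proof.** Let $s\le1/6$. Apply (7) with variance $1/4$, and Lemma 17 to $\langle v,m\rangle$ with $K=2$. This gives $[m](s)\le6s/(1-3s)\le12s$.

For a node $a$, take $F_\pm$ from (2). Both have Hessian between $0$ and $2I$, by Theorem 4 for the smaller instances. Gaussian integration gives
$$
e^{F_\pm(y)}=c\int e^{F_\pm(x)-2|x-y|^2}dx,
$$
with the same constant $c$ for both signs. Let $\nu_{\vartheta,y}$ be the distribution of Lemma 17 for $F=\vartheta F_++(1-\vartheta)F_-$. Differentiating the logarithm of its normalizing constant in $\vartheta$ shows that
$$
(F_+-F_-)(y)=\int_0^1\mathbb E_{\nu_{\vartheta,y}}(F_+-F_-)\,d\vartheta.
$$
By Lemma 14, $F_+-F_-$ is $4D$-Lipschitz in the maximum norm, and hence in the Euclidean norm. Lemma 17 and (2) now give $[\ell_a](s)\le2s+24Ds\le25Ds$.

The linear map $g\mapsto Y_t$ has operator norm $\sqrt\tau$. By (8), (9) and induction on $t$,
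$$
[X_t](s)\le\sqrt\tau\,s+12\tau s\le s.
$$
So at $s=1/(100D)$, every listed $u$ has $[u](s)\le1/4$. By Lemma 13(d), $[\psi](1/4)\le1$. Hence $[f](s)\le1$ in all cases, which implies (10). ∎

### 5.4 Bounded independence suffices

A random vector is *$K$-wise Gaussian* if any $K$ or fewer of its coordinates are independent standard Gaussians. The *outputs* of the chain are the functions $m_w(X_t)$ and $\operatorname{sech}(X_{t,w}+\bar\theta_w)$. They take values in $[-1,1]$.

**Lemma 19.** *Let $k\ge2$ and $N=2048(100D)^2k^3$. Let $g^\circ=N^{-1/2}\sum_{i=1}^Ng^{(i)}$, where the $g^{(i)}$ are independent $2k^2$-wise Gaussian vectors. Let $g$ be a standard Gaussian. Then every product $P$ of at most $k$ outputs satisfies*
$$
|\mathbb EP(g^\circ)-\mathbb EP(g)|\le7NkD^2n\,2^{-k}.
$$

**Proof.** Replace the vectors $g^{(i)}$ by standard Gaussians one at a time, conditioning on the other summands. It suffices to prove the bound $7kD^2n2^{-k}$ for one replacement.

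So fix an arbitrary shift $x_0$. Regard every quantity in the chain as a function of $x$, through $g=x_0+N^{-1/2}x$. We write $\mathbb E$ and $\|\cdot\|_p$ when $x$ is a standard Gaussian, and $\mathbb E'$ and $\|\cdot\|_p'$ when $x$ is $2k^2$-wise Gaussian. The two expectations agree on polynomials of degree at most $2k^2$.

*Step 1: polynomial approximation under the Gaussian law.* Let $\tilde f$ be the orthogonal projection of $f$, in Gaussian $L^2$, onto polynomials of degree less than $k$. The map $f\mapsto\tilde f$ is linear and fixes affine functions.

The Maurey–Pisier inequality [Pis86] states that a smooth vector-valued function $v$ satisfies
$$
\mathbb E|v-\mathbb Ev|^p\le(\pi/2)^p\,\mathbb E|\nabla v(x)\,x'|^p,
$$
where $x'$ is an independent standard Gaussian. For Euclidean-valued $v$ and $p\ge2$, it follows that
$$
\big\||v-\mathbb Ev|\big\|_p\le2\sqrt p\,\big\||\nabla v|_F\big\|_p.
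$$
By Gaussian integration by parts, all derivatives of $f-\tilde f$ of order less than $k$ have mean zero. Its derivatives of order $k$ are those of $f$. Apply the inequality $k$ times with $p=2k$. For every $f$ in Lemma 18 we obtain
$$
\|f-\tilde f\|_{2k}\le\big(2\sqrt{2k}\cdot100Dk\,N^{-1/2}\big)^k=16^{-k}. \tag{11}
$$
A single application gives $\|f-\mathbb Ef\|_{2k}\le1/16$. Hence
$$
\|\tilde f-\mathbb Ef\|_{2k}'=\|\tilde f-\mathbb Ef\|_{2k}\le1/8. \tag{12}
$$

*Step 2: local relations under bounded independence.* Let $u$ and $\psi$ be as in Lemma 18. Let $R$ be the Taylor polynomial of $\psi$ of degree $k-1$ at $\mathbb Eu$. By Lemma 13(d), $|\psi(y)-R(y)|\le(2|y-\mathbb Eu|)^k$ for all real $y$. By (12), the $L^2$ norm of $\psi(\tilde u)-R(\tilde u)$ is at most $4^{-k}$ under either law.

Under the Gaussian law, (11) and the Lipschitz property of $\psi$ give
$$
\big\|R(\tilde u)-\widetilde{\psi(u)}\big\|_2\le4^{-k}+2\cdot16^{-k}\le2\cdot4^{-k}.
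$$
The function on the left is a polynomial of degree less than $k^2$, so its norm is the same under both laws. Consequently
$$
\big\|\psi(\tilde u)-\widetilde{\psi(u)}\big\|_2'\le\zeta:=3\cdot4^{-k}. \tag{13}
$$

*Step 3: approximation under bounded independence.* Let $\omega_t=\max_w\|X_{t,w}-\tilde X_{t,w}\|_2'$. Projecting (3) gives the exact identity
$$
\widetilde{\ell_a(X_t)}=c_a+2\tilde X_{t,u}+\sum_{a'}\widetilde{\varphi(\ell_{a'}(X_t))}
$$
for every node $a$ at a vertex $u$. By (13), Lemma 14 applies under the primed law, with fields $X_t$ and $\tilde X_t$ and residual $D\zeta$.

For the root $a$ of $(U,b)$ at $w$, we have $m_w=\tanh(\ell_a/2)$. So (5) and one more use of (13) give
$$
\big\|m_w(X_t)-\widetilde{m_w(X_t)}\big\|_2'\le(1+2\eta)\omega_t+D^2n\zeta+\zeta\le2\omega_t+2D^2n\zeta.
$$
Now subtract from (8) its projection. The affine terms cancel, so $\omega_0=0$ and
$$
\omega_t\le\tau\max_{s<t}\big(2\omega_s+2D^2n\zeta\big).
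$$
By induction, $\omega_t\le D^2n\zeta$. Using (13) also for $\operatorname{sech}$, we conclude that every output $f$ satisfies
$$
\|f-\tilde f\|_2'\le4D^2n\zeta=12D^2n\,4^{-k}. \tag{14}
$$

*Step 4: products.* Let $P=f_1\cdots f_r$ with $r\le k$. By (11) and moment matching, each $\tilde f_i$ has $L^{2k}$ norm at most $2$ under both laws. Also
$$
\Big|\prod_if_i-\prod_i\tilde f_i\Big|\le\sum_i|f_i-\tilde f_i|\prod_{j<i}|\tilde f_j|.
$$
By Hölder's inequality, (11) and (14), the expectation of the right side is at most $k2^{k-1}16^{-k}$ under the Gaussian law. Under the primed law it is at most $6kD^2n2^{-k}$. The polynomial $\prod_i\tilde f_i$ has the same expectation under both laws. Hence $|\mathbb EP-\mathbb E'P|\le7kD^2n2^{-k}$. ∎

**Proof of Theorem 5.** Choose $\kappa$ and $T$ by Lemma 15, so that $T=\exp(O(L))$. Let
$$
r=\Big\lceil\frac{16}{\tau}\log\frac{2(T+1)}{\delta}\Big\rceil=O(L),
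$$
and choose $C_0$ so that $C_0L\ge32r/\tau$. Choose $k\ge r$, with $k=O(L^2)$, so that the error in Lemma 19 is at most
$$
\delta_1=\frac{\delta}{2(T+1)n^r}.
$$

*The exact chain.* Run (8) on $g^\circ$. By Lemmas 15 and 19, the mean of $m(X_T)$ is within $2\delta$ of $m(h)$ in each coordinate. The function $\Phi(X_t)^r$ is a sum of at most $n^r$ products of $r$ outputs. So Lemmas 16 and 19 and Markov's inequality give
$$
\Pr\big[\exists t:\Phi(X_t)>(1-\tau/8)\bar\Phi\big]\le(T+1)\big((1-\tau/16)^r+n^r\delta_1\big)\le\delta. \tag{15}
$$

*A finite sample space.* Let $Q\ge(T+1)|W|$ be a power of two. For each $g^{(i)}$, choose a random polynomial of degree less than $2k^2$ over $\mathbb F_Q$, and evaluate it at one distinct point per coordinate. Identify the values with integers $j\in\{0,\dots,Q-1\}$.

For the analysis, let the coordinate be the normal quantile of $(j+\xi)/Q$, where the $\xi$ are independent and uniform on $[0,1]$. This makes $g^{(i)}$ exactly $2k^2$-wise Gaussian. The algorithm uses $\xi=1/2$. The quantile function has derivative $O(\sqrt Q)$ on $[Q^{-1/2},1-Q^{-1/2}]$. So the two values differ by $O(Q^{-1/2})$, except with probability $O(Q^{-1/2})$.

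There are $\exp(O(L))$ coordinates in total. Take $Q=\exp(O(L))$ large enough, and use $O(L)$ bits of precision. Then, except with probability $\delta$, discretization and rounding change each coordinate of the right side of (8) by at most $\delta$, for all $t$. The number of seeds is
$$
Q^{2k^2N}=\exp(O(D^2L^{11})).
$$

*The algorithm.* For each seed, compute $\hat X_0,\dots,\hat X_T$ from (8), with the oracle in place of $m$. Return the average over all seeds of the oracle's answer at $\hat X_T$.

Outside the two exceptional events, we claim that $\|\hat X_t-X_t\|_\infty\le2\delta'$ for all $t$. If this holds at time $s$, then
$$
\Phi(\hat X_s)\le e^{2\delta'}(1-\tau/8)\bar\Phi\le(1-\tau/16)\bar\Phi.
$$
So the oracle is accurate at $\hat X_s$, and by Theorem 4 its answer is within $5\delta'$ of $m(X_s)$. By (8), the error at time $t$ is at most $\delta+5\tau\delta'\le2\delta'$. This proves the claim by induction.

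The exceptional events have probability at most $2\delta$, so they add at most $4\delta$ to the error of the average. Allowing $\delta$ for the final rounding, the total error is at most $5\delta'+4\delta+2\delta+\delta\le12\delta'$. The running time and the range of the output do not depend on the promise $\Phi(h)\le\bar\Phi$. ∎

**Proof of Theorem 8.** For these parameters,
$$
\sup|\varphi'|=\frac{\sqrt{\beta\gamma}-1}{\sqrt{\beta\gamma}+1}\le\frac1{\Delta-1},
$$
and the range of $\varphi$ has length $\log(\beta\gamma)$. So parts (a)–(c) of Lemma 13 hold for $1\le d<\Delta$, with $\Psi(\ell)=\ell$ and $B=\max\{1,\Delta\log(\beta\gamma)\}$. Part (d) has the same proof. The proofs of Theorems 4 and 5 and of Lemmas 9 and 10 now apply unchanged, with $D=\min\{\Delta,n\}$ and $V'=V$. ∎

## 6 A tight analysis for $\lambda=1$

**Proof of Theorem 7.** If $\gamma<\Gamma^*(\beta)$, then $\alpha_d>1$ for some $d$, and $d\ge2$ because $H<1$. In this case Sly and Sun [SS14] rule out an FPRAS on $(d+1)$-regular graphs unless $\mathrm{NP}=\mathrm{RP}$.

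Now let $\gamma\ge\Gamma^*(\beta)$. Each $\alpha_d$ is continuous and decreasing in $\gamma\in(1,1/\beta)$ [LLY12, Section 4]. So $\alpha_d\le1$ for all $d$, every graph is admissible, and Theorem 6 applies.

For the FPRAS we show that Glauber dynamics mixes in polynomial time on every instance, now with $D=n$. We follow the method of [CCYZ25], with a covariance bound that does not depend on the degrees.

*A gap at smaller fields.* Let the field $\lambda$ vary in $(0,1]$. Then $\log\hat x_d<0$. With $s=(\log H)'$ as in Lemma 12, we have $s(0)>0$ because $\gamma>\beta$. Differentiating the fixed-point equation gives
$$
\frac{\partial\log\alpha_d}{\partial\log\lambda}=\frac{s(\log\hat x_d)}{1+\alpha_d}\ge\frac{s(0)}{1+\alpha_d}>0.
$$
So $\alpha_d\le1$ throughout, and this derivative is at least $s(0)/2$. At $\lambda=1-t$ we therefore have $\sqrt{\alpha_d}\le1-ct$ for all $d$, where $c=s(0)/4$.

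*Covariances.* Fix $\lambda=1-t$ with $0<t<1$. Perturb the logarithm of the field at each vertex $u$ at rate $\rho_u$, where $|\rho_u|\le\deg(u)+1$. Differentiating the recursion of Section 5.1 gives
$$
\dot\ell_a=\rho_u-\sum_{a'}H(\ell_{a'})\dot\ell_{a'}.
$$
A non-root node at $u$ has $H(\ell_a)\le\gamma^{-\deg(u)}$. Put $y_a=\sqrt{H(\ell_a)}\,|\dot\ell_a|$. By Lemma 12 and Cauchy–Schwarz,
$$
y_a\le(\deg(u)+1)\gamma^{-\deg(u)/2}+(1-ct)\max_{a'}y_{a'}.
$$
Hence $y_a=O(1/t)$, and a root at $v$ has $|\dot\ell_a|=O((\deg(v)+1)/t)$.

Let $x_v$ be the indicator that $v$ is blue, and let $p_v=\mathbb Ex_v$. For a root at an unblocked $v$,
$$
\dot\ell_a=\sum_u\rho_u\,\frac{\operatorname{Cov}(x_v,x_u)}{\operatorname{Var}(x_v)}.
$$
The signs of the $\rho_u$ are arbitrary. So the matrix in this sum has weighted absolute row sums $O(1/t)$, and hence spectral radius $O(1/t)$. Its eigenvalues are nonnegative and its trace is at most $n$. Thus, for every instance,
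$$
\operatorname{Cov}(x)\preceq K(t)\operatorname{diag}(p),\qquad K(t)=\min\{n,O(1/t)\}. \tag{16}
$$

*Small fields.* Choose a constant $t_0<1$ with $(1-t_0)\max_{d\ge0}(d+1)\gamma^{-d}\le1/2$. At field $1-t_0$, an update makes $v$ blue with probability at most $(1-t_0)\gamma^{-\deg(v)}$. Give a disagreement at $u$ the weight $\deg(u)+1$. Summed over the neighbors of $u$, updates create expected disagreement weight at most $\deg(u)/2$.

Path coupling therefore contracts by a factor $1-1/(2n')$, where $n'$ is the number of free vertices. This gives spectral gap at least $1/(2n')$ [LP17, Theorem 13.1]. Equivalently, at this field every function $f$ satisfies
$$
\operatorname{Var}(f)\le2\sum_v\mathbb E\operatorname{Var}(f\mid x_{-v}). \tag{17}
$$

*Localization.* Draw $x$ at field $1$, and reveal each blue vertex at an independent uniform time in $[0,1]$. Let $S_t$ be the set revealed by time $t$. Given the history, $x$ has the Gibbs distribution with $S_t$ fixed to blue and field $1-t$.

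In this conditional distribution, an unrevealed vertex $v$ is revealed at rate $p_v/(1-t)$. The martingale $\mathbb E[f\mid S_t]$ then jumps by $\operatorname{Cov}(f,x_v)/p_v$. So $\mathcal V(t)=\mathbb E\operatorname{Var}(f\mid S_t)$ satisfies
$$
-\mathcal V'(t)=\frac1{1-t}\,\mathbb E\sum_{v\notin S_t,\ p_v>0}\frac{\operatorname{Cov}(f,x_v)^2}{p_v}\le\frac{K(t)}{1-t}\,\mathcal V(t),
$$
by (16) and Cauchy–Schwarz. Integration gives $\operatorname{Var}(f)\le n^{O(1)}\mathcal V(t_0)$.

Apply (17) conditionally on $S_{t_0}$. Since further conditioning decreases expected variance,
$$
\operatorname{Var}(f)\le n^{O(1)}\sum_v\mathbb E\operatorname{Var}(f\mid x_{-v}).
$$
So Glauber dynamics at field $1$ has spectral gap $n^{-O(1)}$. Every feasible configuration has probability $\exp(-O(n^2))$, so the mixing time is polynomial.

This holds for every instance, and a free vertex is green with probability at least $1/2$. Fixing the vertices to green one at a time, and estimating each probability by sampling, gives an FPRAS. ∎

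## 7 Open Questions

The main remaining question is whether there is an FPTAS at the threshold. Our algorithm is superpolynomial for two reasons: each sample space has quasi-polynomial size, and the recursion has polylogarithmic depth.

Our parameters are fixed. In particular, we do not obtain a quasi-polynomial bound for the hardcore model at $\lambda_c(\Delta)$ when $\Delta$ grows polynomially with $n$. It would be interesting to combine isolated sets with the compression method of [YZ26].

Lemma 19 uses only derivative bounds and a stable system of local equations. Other counting problems with these two properties may admit the same derandomization.
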